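\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{\mathbb{H}om}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}

\begin{document}

\title[A nonamenable factor with the Jung property]{A nonamenable II$_1$-factor with a unique embedding into its ultrapower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonamenable separable II$_1$-factor $N$ for which Brown's space $\Hom(N,N^\omega)$ is a single point: every embedding of $N$ into its ultrapower is unitarily conjugate to the diagonal one. So Jung's characterization of the hyperfinite factor fails without the assumption of Connes embeddability. Moreover, $M_2(\mathbb C)\otimes N$ does not embed into $N^\omega$. The main tool is a stability theorem for approximate representations, valid in every finite von Neumann algebra.
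\end{abstract}

\maketitle

\section{Introduction}

A good way to probe a II$_1$-factor is to ask in how many ways it embeds into an ultrapower. Brown \cite{Br} made this question into an invariant.

\begin{defn}
For separable II$_1$-factors $N,M$ and a free ultrafilter $\omega$ on $\mathbb N$, let $\Hom(N,M^\omega)$ be the set of unitary conjugacy classes of unital embeddings $N\to M^\omega$. We say that $N$ has the \emph{Jung property} if $\Hom(N,N^\omega)$ is a point.
\end{defn}

The hyperfinite factor $R$ has the Jung property. Jung \cite{Ju} proved that if $N\subset R^\omega$ and $N\not\cong R$, then $\Hom(N,R^\omega)$ has at least two points. Brown and Ozawa showed that it is then nonseparable and infinite-dimensional \cite[Theorem 4.7 and Appendix]{Br}. Popa \cite{Po2} asked how large the space is for other targets. Atkinson and Kunnawalkam Elayavalli \cite{AK} proved nonseparability for every ultraproduct of II$_1$-factors, again for nonamenable $N\subset R^\omega$.

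All these arguments start from matrix approximations of $N$, which need not exist \cite{MIP}. This leaves the question whether uniqueness of embeddings characterizes amenability or only does so among embeddable factors. It is \cite[Question 3.3.12]{AGK} and \cite[Problem 33]{Ku}. Goldbring \cite{Go} showed that an enforceable factor would be a counterexample, if one existed. We give an unconditional answer.

\begin{thm}\label{main}
There is a finitely generated nonamenable ICC group $\Gamma$ such that, for $N=L(\Gamma)$, every nonzero normal $*$-homomorphism $N\to N^\omega$ is unital and unitarily conjugate to the diagonal embedding.
\end{thm}

In particular:
\begin{enumerate}
\item There is a nonamenable factor with the Jung property. The dichotomy of Brown and Ozawa and its extension in \cite{AK} both fail for non-embeddable factors.
\item Every embedding $N\to N^\omega$ lifts to a sequence of automorphisms. So a nonamenable factor can be self-tracially stable, which was left open in \cite{AK,AGK}.
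\item $M_2(\mathbb C)\otimes N$ does not embed into $N^\omega$. This answers \cite[Problem 42]{Ku}.
\end{enumerate}

The proof has two halves. The first turns approximate representations of certain Kazhdan groups into true ones, in any finite von Neumann algebra. The second amalgamates six of these groups in a way that no algorithm can follow. True representations of Kazhdan groups are computable, so they are forced to cross the amalgamated subgroups, and this pins them down.

Several ideas are borrowed. Improving almost invariant elements with a property (T) random walk is the method of Kun and Thom \cite{KT}. It underlies OpenAI's non-sofic group, which is built from elementary matrices over a Leavitt algebra (see \cite{FF}), and the non-hyperlinear groups of \cite{ALT}. Those works concern permutations and matrices, and we use none of their results. Our loop of testing many copies, amplifying and repeating imitates \cite{MIP}. The averaging in Section \ref{sec:lift} comes from \cite{Ka,BLR}, and Section \ref{sec:stab} was suggested by Monod's argument for lamplighter groups \cite{Mo}. Playing isolation against computability goes back to Macintyre \cite{Ma}. Our use of a diagonal subgroup is a form of the comultiplication method of \cite{IPV}.

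The paper is organized as follows. Section \ref{sec:G} introduces the Kazhdan groups and Section \ref{sec:tech} collects some estimates. In Section \ref{sec:lift} we lift large finite subgroups with uniformly bounded error, and in Section \ref{sec:stab} we deduce stability. The group $\Gamma$ is built in Section \ref{sec:Gamma}, and Theorem \ref{main} is proved in Section \ref{sec:hom}.

\section{Groups with many commuting copies of themselves}\label{sec:G}

Let $\mathcal L$ be the $\mathbb F_2$-algebra generated by $s_0,s_1,t_0,t_1$ with $t_is_j=\delta_{ij}$ and $s_0t_0+s_1t_1=1$. Clopen subsets of the Cantor set $\mathcal C$ are commuting idempotents of $\mathcal L$, and Thompson's group $\mathsf V$ lies in $\mathcal L^\times$. Call the dyadic rationals in $(0,1)$ \emph{sites}; Thompson's group $\mathsf F$ permutes them. Fix a finitely presented group $\Lambda$ and put
$$\A=\mathbb F_2[\Lambda]\otimes\Big(\big(\textstyle\bigotimes_s\mathcal L_s\big)\rtimes\mathsf F\Big).$$
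This algebra is finitely presented, since $\mathsf F$ is finitely presented, has finitely generated site stabilizers, and is transitive on sites and on unordered pairs of sites.

Clopen subsets of $\mathcal C^{\rm sites}$ are idempotents of $\A$. Any two nonempty ones $p,p'$ are equivalent: $p=yx$ and $p'=xy$ with $x\in p'\A p$ and $y\in p\A p'$. Here $x,y$ can be taken in the tensor product over any nonempty set of sites on which $p$ and $p'$ depend. Let $G(p)$ be the group generated by the sets $1+q\A q'$, where $q,q'\subset p$ are disjoint clopen sets, and put $G=G(1)$.

\begin{lem}\label{partition}
If $p=p_1+\dots+p_k$ is a partition into $k\ge2$ nonempty clopen sets, then $G(p)$ is generated by the sets $1+p_i\A p_j$, $i\ne j$. Hence $G(p)\cong\mathrm{EL}_k(\A)$.
\end{lem}

\begin{proof}
Splitting $q$ and $q'$ along the partition, it is enough to treat $x\in q\A q'$ with $q,q'\subset p_1$. Choose $y\in q'\A p_2$ and $y'\in p_2\A q'$ with $yy'=q'$. Then $1+x=[1+xy,1+y']$.
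\end{proof}

So $G(p)$ is perfect and has property (T) \cite{EJ}. Fix a partition $1=p_1+\dots+p_6$, and let $\pr\colon H=\mathrm{St}_6(\A)\to G$ be the Steinberg group. It is finitely presented \cite{KM}, has property (T) \cite{EJ}, and satisfies $H_1(H)=H_2(H)=0$ \cite[Theorem 5.10]{Mi}. It is generated by finitely many conjugates $f_j=w_jfw_j^{-1}$, $1\le j\le l$, of the involution $f=x_{12}(1)$. We fix a finite presentation on these generators.

Let $\sigma$ be the endomorphism of $\A$ that fixes $\Lambda$, moves $\mathcal L_s$ to $\mathcal L_{s/2}$, and rescales $\mathsf F$ into $(0,\frac12)$. If $p$ depends only on sites $s>\frac12$, it commutes with $\sigma(\A)$, and
$$\kappa_p(g)=1+p(\sigma(g)-1)$$
defines a homomorphism $G\to G(p)$. Note that $\kappa_{p+q}=\kappa_p\kappa_q$ pointwise for disjoint $p,q$. Fix two sites $s>\frac12$, and proper nonempty clopen sets $E_0$ at the first and $I_0$ at the second. Put $p_0=E_0I_0$ and $\kappa=\kappa_{p_0}$. We may assume $p_0\subsetneq d:=p_1+\dots+p_5$.

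\begin{lem}\label{kappa}
\begin{enumerate}
\item The maps $\kappa_p$, $p\neq0,1$, and $\kappa\circ\kappa$ are all conjugate in $G$.
\item There is a homomorphism $\lambda\colon G\to H$ with $\pr\circ\lambda=\kappa$.
\item The formula $\iota(x)=1+p_0(x-1)$ defines an embedding $\Lambda\to G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x,y$ implement an equivalence between $p$ and $p'$. If these are disjoint, the swap $1+p+p'+x+y=(1+x)(1+y)(1+x)$ conjugates $r\in p\A p$ to $xry$. If $p,p'$ are any proper subsets of a clopen set $q$, three such swaps achieve the same inside $G(q)$. This handles the $\kappa_p$. Next choose $t\in\mathsf F$ with $t(s)=s/2$ for $s\le\frac12$. Then $\sigma^2=\Ad t\circ\sigma$, so $\kappa\circ\kappa=\Ad t\circ\kappa_p$ with $p=t^{-1}p_0\sigma(p_0)t$. Use the equivalence $x=tp$.

(2) The image of $\mathrm{St}_5(\A)$ in $H$ is a central extension of $G(d)$ \cite[proof of Theorem 5.1]{Mi}. Split $p_0=p+q$. The maps $\kappa,\kappa_p,\kappa_q$ are conjugate in $G(d)$ and $G$ is perfect, so the map $\kappa_*\colon H_2(G)\to H_2(G(d))$ satisfies $\kappa_*=2\kappa_*$. Thus it vanishes, and the pulled-back extension splits.

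(3) Put $x_p=1+p(x-1)$. By Whitehead's lemma, $x_px_q^{-1}\in G$ for disjoint nonempty $p,q$. With $p_0,p,q$ disjoint, $x_{p_0}=(x_{p_0+p}x_q^{-1})(x_px_q^{-1})^{-1}$.
\end{proof}

From now on, clopen sets called $I,J,C,D$ live at the second site. Let $\Omega(I)\subset G$ be defined like $G(I)$, with the copy of $\mathcal L$ at that site in place of $\A$. Lemma \ref{partition} applies to it, so it has property (T). The group $\mathsf V$ at that site is generated by swaps, and the stabilizer of $I$ in it lies in $\Omega(I)\Omega(\mathcal C\setminus I)$. The group $\Omega(I_0)$ normalizes $G(p_0)$ and $G(1-p_0)$, and so does $\sigma(G)$. To see this, partition along a third site $s>\frac12$.

\section{Technical facts}\label{sec:tech}

Until the end of Section \ref{sec:stab}, $M$ carries a faithful normal finite trace $\tau$, \emph{not necessarily normalized}. Distances are measured in $\|\cdot\|_2$. Let $\psi$ assign a unitary of $M$ to each generator of $H$, with \emph{defect} at most $\e>0$. This means that each defining relator goes within $\e$ of $1$. Fix a word for every group element and put $\p=\psi\circ\lambda$. Every fixed relation of $G$ then holds for $\p$ up to $O(\e)$. Implied constants never depend on $M$ or $\psi$.

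For a finitely generated $Q\subset G$, let $\nabla_Q(x)$ be the maximum of $\|[\p(s),x]\|_2$ over a fixed finite symmetric generating set. Define $\nabla_H$ in the same way from $\psi$.

\begin{lem}\label{heat}
If $Q$ has property (T), there is a constant $C_Q$ such that every contraction $x$ is within $O(\nabla_Qx)$ of a contraction $y$ with $\nabla_Qy\le C_Q\e$. We may take $y$ to be a convex combination of conjugates of $x$ by words of length $O(1+\log^+(\nabla_Qx/\e))$.
\end{lem}

\begin{proof}
Let $\Delta$ be the normalized Laplacian. By \cite{Oz}, $\Delta^2-c\Delta$ is a sum of hermitian squares in $\mathbb R[Q]$ for some $c>0$. In the free group ring this identity has finitely many error terms $g-g'$, where $g=g'$ in $Q$. Let words act on $L^2(M)$ by conjugation and put $\mathcal E(x)=\langle\Delta x,x\rangle\asymp(\nabla_Qx)^2$. For a contraction $x$,
$$2\operatorname{Re}\langle(g-g')x,x\rangle=\|g'x-x\|_2^2-\|gx-x\|_2^2=O(\e\nabla_Qx+\e^2).$$
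Hence $\|\Delta x\|_2^2\ge\frac c2\mathcal E(x)$ as long as $\nabla_Qx>C_Q\e$. Replacing $x$ by $x-\frac12\Delta x$ moves it by $O(\mathcal E(x)^{1/2})$ and lowers $\mathcal E$ by at least $\frac12\|\Delta x\|_2^2$. Repeat until $\nabla_Q\le C_Q\e$.
\end{proof}

The next seminorm measures the distance to the bicommutant of $G(p)$:
$$\beta_p(x)=\sup\{\|[x,y]\|_2:\ \|y\|\le1,\ \nabla_{G(p)}y\le C_{G(p)}\e\}.$$
It obeys the Leibniz inequality. By Lemma \ref{heat}, for all contractions $x,y$,
\begin{equation}\label{hull}
\|[x,y]\|_2\le\beta_p(x)+O(\nabla_{G(p)}y).
\end{equation}
So $\beta_q(\Ad\p(g)x)\le\beta_p(x)+O(\e)$ whenever $gG(p)g^{-1}\subset G(q)$. We will often use the standard inequality
$$\|g(x)y-yg(x')\|_2\le\operatorname{Lip}(g)\|xy-yx'\|_2\qquad(x,x'\text{ normal}).$$

\begin{lem}\label{dixmier}
A self-adjoint contraction $x$ with $\beta_p(x)\le\delta$, where $\delta\ge\e$, is within $O(\delta)$ of a self-adjoint contraction $x'$ with $\beta_p(x')=O(\sqrt{\delta\e})$.
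\end{lem}

\begin{proof}
Put $x_0=x$. Exponentiating the real or imaginary part of an almost optimal $y$ gives a unitary $w_j$ with $\nabla_{G(p)}w_j=O(\e)$ and $\beta_p(x_j)=O(\|[x_j,w_j]\|_2)$. Put $x_{j+1}=\frac12(x_j+w_jx_jw_j^*)$. For $j\le k=\lceil\delta/\e\rceil$, the element $x_j$ is an average of unitary conjugates of $x$, each within $O(\delta)$ of $x$ by \eqref{hull}. Therefore
$$\tfrac14\sum_{j<k}\|[x_j,w_j]\|_2^2=\|x\|_2^2-\|x_k\|_2^2=O(\delta^2).$$
Take $x'=x_j$ for the smallest term.
\end{proof}

\begin{lem}\label{threshold}
Suppose the spectral projection of a self-adjoint $x$ for a fixed interval has trace $O(\delta^2)$. For each small $\eta>0$ there is a $t$ in that interval such that $1_{(-\infty,t]}(x)$ is within $O(\sqrt\eta\,\delta)$ of an $\eta^{-1}$-Lipschitz function of $x$.
\end{lem}

\begin{proof}
Some subinterval of length $\eta$ carries trace $O(\eta\delta^2)$. Interpolate linearly across it.
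\end{proof}

\section{Uniform lifts of finite subgroups}\label{sec:lift}

Write $E_0=E_L\sqcup E_R$, and choose $\alpha_L,\alpha_R\in\mathsf V$ at the first site mapping $E_0$ onto the two halves. For $n=2^k$, words of length $k$ in $\alpha_L,\alpha_R$ cut $E_0$ into $n$ pieces. Their unions form a group $W=W_n\cong(\Z/2)^n$ under symmetric difference. We want to lift the involutions $\kappa_{eI_0}(\pr f)$, $e\in W$, with errors independent of $n$.

Split $I_0=I_1\sqcup I_2=D_1\sqcup D_2\sqcup D_3$, with all $I_i\cap D_j$ nonempty. For each proper nonempty $I$ choose $v_I\in\mathsf V$ at the second site with $v_II_0=I$ and $v_{I_0}=1$. Given a map $u$ from $W$ to the self-adjoint unitaries of $M$, put
$$u_I(e)=\Ad\p(v_I)\,u(e),\qquad u_\emptyset(e)=1,\qquad u^j_I(e)=\Ad\p(\sigma(\pr w_j))\,u_I(e).$$
We omit the subscript $I_0$.

\begin{defn}
We call $u$ a \emph{$\delta$-system} if the following hold for all $e,e'\in W$.
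\begin{enumerate}
\item[(S1)] $\nabla_{\Omega(I_0)G(1-p_0)}\,u(e)\le\delta$ and $\beta_{p_0}(u(e))\le\delta$.
\item[(S2)] $u(e)u(e')u(e+e')$ and $u_{I_1}(e)u_{I_2}(e)u(e)$ are within $\delta$ of $1$.
\item[(S3)] The group commutators of $u^j(e)$ and $u^{j'}(e')$, for disjoint $e,e'$, are within $\delta$ of $1$. So is $r(u^1(E_0),\dots,u^l(E_0))$ for each defining relator $r$ of $H$.
\end{enumerate}
If only (S1) and (S2) hold, we call $u$ a \emph{weak} $\delta$-system.
\end{defn}

\begin{prop}\label{improve}
There is a constant $C$, independent of $n$, such that if $\delta\ge C\e$, then every (weak) $\delta$-system is within $C\delta$ of a (weak) $\delta/2$-system, uniformly on $W$.
\end{prop}

The proof occupies the next three subsections. We argue by contradiction, so consider a sequence of counterexamples with $\delta/\e\to\infty$. It suffices to find $\delta/2$-systems at distance $O(\delta)$. Write $x\approx y$ for $\|x-y\|_2=o(\delta)$. All estimates are uniform in the parameters from $W$.

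\subsection{Random averages}
First we move $u$ by $O(\delta)$ so that the quantities in (S1) are $o(\delta)$. Apply Lemma \ref{dixmier}, and then Lemma \ref{heat} for $\Omega(I_0)G(1-p_0)$. This group normalizes $G(p_0)$, so the second step raises $\beta_{p_0}$ only by $O(\e\log(\delta/\e))$. Finally return to self-adjoint unitaries by Lemma \ref{threshold}, with $\eta\to0$ slowly. The errors in (S2) and (S3) remain $O(\delta)$.

Now $\Ad\p(v)u_I\approx u_{vI}$ for $v\in\mathsf V$. Up to $o(\delta)$, the element $u_I(e)$ commutes with each element of $\Omega(I)G(1-E_0I)$, and $\beta_{E_0I}(u_I(e))=o(\delta)$. By \eqref{hull}, the $u^j_I(e)$ and $u^{j'}_J(e')$ commute up to $o(\delta)$ when $I\cap J=\emptyset$.

Cut each $I_i\cap D_j$ into $m$ \emph{atoms}, in a way fixed in advance for each $m$. We let $m\to\infty$ so slowly that all errors which are $o(\delta)$ for each fixed $m$ remain $o(\delta)$. Call a bounded element $\zeta$ \emph{central} if $\nabla_G\zeta=o(\delta)$. By Lemma \ref{heat}, $\zeta\approx\zeta'$ with $\nabla_G\zeta'=O(\e)$. So $\zeta$ commutes, up to $o(\delta)$, with all the $\p(v)$ and $u^j_J(e)$ that will occur.

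A \emph{frame} is a tuple $\mathbf J$ of disjoint, possibly empty, clopen subsets of $I_0$. The \emph{pattern} of a pair of frames records which cells of the partition of $\mathcal C$ that they generate are nonempty. Let $x(\mathbf J)$ be a word in the $u_J(e)$ and $u_J^j(e)$, where the $J$ are unions of members of $\mathbf J$. We allow $x$ to be averaged over parameters from $W$.

\begin{lem}\label{average}
Let $\mathbf J,\mathbf J'$ be random frames on which the values of $x$ are within $O(\delta)$ of each other. Suppose that for independent samples the pairs $(\mathbf J_1,\mathbf J_2)$, $(\mathbf J_1,\mathbf J'_2)$, $(\mathbf J'_1,\mathbf J'_2)$ have one and the same pattern, with probability tending to $1$. Then $\E x(\mathbf J)\approx\E x(\mathbf J')$.
\end{lem}

\begin{proof}
Pairs with the same pattern are conjugate under $\mathsf V$. So the distance between the two values of $x$ depends only on the pattern, up to $o(\delta)$. Now use
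$$\|\E x-\E x'\|_2^2=\E\|x_1-x_2'\|_2^2-\tfrac12\E\|x_1-x_2\|_2^2-\tfrac12\E\|x'_1-x'_2\|_2^2.\qedhere$$
\end{proof}

Call a random word $s=1+O(\delta)$ \emph{local} if its frame is chosen as follows. Each atom independently joins one member of the frame or none. The law is fixed, depends only on whether the atom lies in $I_1$ or $I_2$, and gives ``none'' positive probability.

\emph{The average of a local word is central.} Indeed, by Lemma \ref{average} it changes by $o(\delta)$ if we only use the atoms in $D_j$. It then commutes with $G(1-E_0D_j)$, and these three groups generate $G$ by Lemma \ref{partition}. Also $\beta_{p_0}(\E s)=o(\delta)$, term by term.

Given finitely many local words $t$, called \emph{tests}, put $a=\sum_t\E|t-1|^2$. This is central and $\tau(a)=O(\delta^2)$. Fix a small $c>0$. Lemma \ref{threshold} gives a central spectral projection $z$ of $a$, cut at a point of $[c,2c]$, such that
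$$\beta_{p_0}(z)=o(\delta),\qquad za\le2c,\qquad\tau(1-z)=O(\delta^2/c),\qquad\|za\|_2=O(\sqrt c\,\delta).$$
Constants in expressions $O(\sqrt c\,\delta)$ will not depend on $c$.

Say that $s$ is \emph{derived} from the tests if, up to $o(\delta)$, it is a product of boundedly many conjugates of tests and their inverses. The conjugating elements must be words in the $u_J^j(e)$ and $u_J(e)$. The frames are arbitrary, but each test must have its $W$-parameters correctly distributed; auxiliary random variables are allowed.

Let $\zeta\ge0$ be central. Conjugating a test changes $\tau(\zeta|t-1|^2)$ by $o(\delta^2)$. The same goes for moving its frame by $\mathsf V$, and the tests we use equal $1$ on frames with an empty member. So derived words satisfy
\begin{equation}\label{derived}
\E\,\tau(\zeta|s-1|^2)\le O(\tau(\zeta a))+o(\delta^2).
\end{equation}

\subsection{Weak systems}
Here the tests are $u_J(e)u_J(e')u_J(e+e')$ and $u_J(e)u_{J'}(e)u_{J\sqcup J'}(e)$, with $e,e'$ independent and uniform. We will use the identity
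\begin{equation}\label{expand}
s_1\cdots s_k-1=\sum_i(s_i-1)+\sum_{i<j}(s_i-1)s_{i+1}\cdots s_{j-1}(s_j-1).
\end{equation}

\begin{lem}\label{second}
If $s$ is a product of boundedly many local derived words, then $\|z\,\E(s-1)\,z\|_2=O(\sqrt c\,\delta)$.
\end{lem}

\begin{proof}
Let $\zeta\ge0$ be central with $\|\zeta\|_2=O(\delta)$. The first test has the same law as its inverse, and the second is conjugate to its inverse up to $o(\delta)$. So for either test $\E\tau(\zeta(t-1))$ is real up to $o(\delta^2)$, and its real part is $-\frac12\E\tau(\zeta|t-1|^2)$.

Now let $s$ be a single local derived word, and put $\mu=\E(s-1)$. Expand $s$ into conjugates of tests and apply \eqref{expand}. The linear terms were just estimated, and the quadratic ones are bounded by Cauchy--Schwarz and \eqref{derived}. Thus
$$|\tau(\zeta\mu)|\le O(\tau(\zeta a))+o(\delta^2).$$
Since $\mu$ is central, we may take for $\zeta$ the positive and negative parts of the real and imaginary parts of $z\mu z$. This gives $\|z\mu z\|_2\le O(\|za\|_2)+o(\delta)=O(\sqrt c\,\delta)$. The same bound holds for $z\,\E|s-1|^2z=-2\operatorname{Re}z\mu z$.

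For a product, use \eqref{expand} again, with the operator Cauchy--Schwarz inequality
$$\|z\E(xy)z\|_2\le\|z\E(xx^*)z\|_2^{1/2}\,\|z\E(y^*y)z\|_2^{1/2}.\qedhere$$
\end{proof}

For $I\in\{I_0,I_1,I_2\}$, let $J$ be a uniformly random union of atoms of $I$, and let $r\in W$ be uniform. Put
$$y_J=u_J(e+r)u_J(r),\qquad X_I(e)=y_Jy_{I\setminus J},\qquad b_I(e)=\E X_I(e).$$
Then $b_I(e)=u_I(e)+O(\delta)$ and $b_I(0)=1$. Substituting $r+e$ for $r$ shows that $b_I(e)^*\approx b_I(e)$.

By Lemma \ref{average}, $b_{I_0}$ changes by $o(\delta)$ if we require $J\subset D_j$. It then commutes with $\Omega(I_0\setminus D_j)$, and these groups generate $\Omega(I_0)$. So $b_{I_0}$ satisfies (S1) up to $o(\delta)$; the other parts of (S1) hold term by term. Refining the atoms also changes $b_I$ by $o(\delta)$. Passing to a common refinement gives $\Ad\p(v_{I_i})b_{I_0}\approx b_{I_i}$.

Consider either of the products, with independent factors,
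$$X_{I_0}(e)X_{I_0}(e')X_{I_0}(e+e'),\qquad X_{I_1}(e)X_{I_2}(e)X_{I_0}(e).$$
The three random sets cut $I_0$ into eight cells $C$. For each of the six sets $A=J$ or $I\setminus J$ that occur, write $y_A=s_A\prod_{C\subset A}y_C$. Then $s_A$ is local, and it is derived from the second test. Move all the $y_C$ to the right. This conjugates each $s_A$, but only the cells inside $A$ matter, so it stays local and derived.

On the right there remains, for each cell $C$, a local word $u_C(e_1)\cdots u_C(e_k)$ in which every $e_i$ is uniform and $\sum e_i=0$. This word is derived from the first test. To see this, multiply on the left by $u_C(e_0)$ with $e_0$ uniform and independent, and absorb the letters one at a time.

By Lemma \ref{second}, both $b_{I_0}(e)b_{I_0}(e')b_{I_0}(e+e')$ and $b_{I_1}(e)b_{I_2}(e)b_{I_0}(e)$ equal $1+O(\sqrt c\,\delta)$ under $z$. Taking $e'=e$ shows that $z\operatorname{Re}b_{I_0}(e)z+1-z$ is within $O(\sqrt c\,\delta)$ of a self-adjoint unitary. These unitaries form a weak $O(\sqrt c\,\delta)$-system at distance $O(\delta/\sqrt c)$ from $u$. Choosing $c$ small proves the weak case.

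\subsection{Systems}
Iterating the weak case, we may assume that the errors in (S1) and (S2) are $o(\delta)$, and those in (S3) are $O(\delta)$. For a word $t$ from (S3), let $t_J$ be the same word in the $u^j_J$. Then $t_{J\sqcup J'}\approx t_Jt_{J'}$.

Take as tests the $t_J$, with $J$ a uniformly random union of atoms. For the commutators, choose $q\in W$ uniformly, and then $e\subset q$ and $e'\subset E_0\setminus q$ uniformly.

The commutator word for any \emph{fixed} disjoint $e,e'$ is derived from these tests. Indeed, split $e$ and $e'$ along a uniform $q$. Each of the four resulting pairs is separated by one of $q$, $E_0\setminus q$, $q+e$, $q+e'$, and each of these sets is uniform. Then write each member of the pair as a sum of two uniform subsets of its side. Additivity reduces the commutator to sixteen tests.

Fix $t$ from (S3), and put $\mu=\E(t_J-1)$ and $h=-2\operatorname{Re}\mu=\E|t_J-1|^2$. Applying \eqref{derived} with $\zeta=zhz$ gives
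$$\|zhz\|_2^2\le O(c\,\tau(h))+o(\delta^2)=O(c\delta^2).$$
Up to $o(\delta^2)$, the number $D=\|z(t_J-1)\|_2^2$ is the same for all nonempty $J$. So for nonempty $J\subset I_1$ and $J'\subset I_2$ we have, up to $o(\delta^2)$,
$$D=\|z(t_J^*-t_{J'})\|_2^2=2D-2\operatorname{Re}\tau\big((t_J-1)z(t_{J'}-1)\big).$$
Average over independent random $J,J'$. By Lemma \ref{average} both factors average to $\mu+o(\delta)$, whence
$$D=2\operatorname{Re}\tau((z\mu z)^2)+o(\delta^2)\le\tfrac12\|zhz\|_2^2+o(\delta^2)=O(c\delta^2).$$
Thus $zu(e)z+1-z$ is within $o(\delta)$ of an $O(\sqrt c\,\delta)$-system. This completes the proof of Proposition \ref{improve}. \qed

\begin{prop}\label{systems}
For every $n=2^k$ there is a $C\e$-system $u$ on $W_n$, with $C$ independent of $n$, such that $u(e)=\p(\kappa_{eI_0}(\pr f))+O_n(\e)$.
\end{prop}

\begin{proof}
For $n=1$, round $\p(\kappa(\pr f))$ to a self-adjoint unitary. Given a $C\e$-system on $W_n$, consider the map
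$$(e,e')\mapsto\Ad\p(\alpha_L)u(e)\cdot\Ad\p(\alpha_R)u(e')$$
on $W_{2n}=W_n\times W_n$. By (S1) and \eqref{hull}, everything built from the left factor commutes up to $O(\e)$ with everything built from the right one. So after rounding this is an $O(\e)$-system. Finitely many applications of Proposition \ref{improve} make it a $C\e$-system, at a total cost of $O(\e)$.
\end{proof}

\section{Stability}\label{sec:stab}

Fix a finite symmetric set $Y\subset H$ containing $1$, the generators, and all initial segments of the defining relators. Represent each $h\in H$ by a word $\hat h$ in the commutator subgroup of the free group $\mathrm{Fr}$ on the $f_j$. With $u$ as in Proposition \ref{systems}, define for $x\in(Y^4)^n\subset H^n$
$$U(x)=\prod_{h\in Y^4}\hat h\big(u^1(e_h),\dots,u^l(e_h)\big),\qquad e_h=\{i:x_i=h\}.$$

\begin{lem}\label{uniform}
$U(x)U(y)=U(xy)+O(\e)$ whenever $x,y,xy\in(Y^4)^n$. The constant does not depend on $n$.
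\end{lem}

\begin{proof}
The level sets of $(x,y)$ generate a Boolean algebra of bounded size. So it suffices to derive $U(x)U(y)=U(xy)$ formally from additivity and (S3) on this algebra. The groups generated by the $u^j(e)$ for different level sets $e$ commute. The product over all level sets of the elements $r(u^1(e),\dots,u^l(e))$ is $1$, so each of them is central. Each of these groups is therefore a quotient of $\mathrm{Fr}/[\mathrm{Fr},\mathrm{Rel}]$, where $H=\mathrm{Fr}/\mathrm{Rel}$. Since $H_1(H)=H_2(H)=0$, Hopf's formula gives $[\mathrm{Fr},\mathrm{Fr}]/[\mathrm{Fr},\mathrm{Rel}]\cong H$. Hence $h\mapsto\hat h$ is multiplicative on each level set.
\end{proof}

Put $\mathcal M=M\bar\otimes B(\ell^2)$ and $\Theta=\lambda\circ\kappa\circ\pr\colon H\to H$. We now allow $\psi$ to take values in the unitary group of any finite-trace corner of $\mathcal M$. We measure the distance between two such maps on the generators and on $1$, up to conjugation by $\U(\mathcal M)$. This pseudometric is complete.

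\begin{prop}\label{gain}
If $\psi$ has defect at most $\e$, then $\psi\circ\Theta$ is within $O(\e)$ of a map with defect at most $\e/2$.
\end{prop}

\begin{proof}
Give $Y^n$ the uniform measure. For $1\le i\le n$ and $g\in Y^2$, let $k_g\in M\otimes B(L^2(Y^{n-1}))$ be the contraction with kernel $U(g_ix^{-1}y)$. Here $x,y$ range over the coordinates other than $i$, and $g_i$ is $g$ placed in coordinate $i$. By Lemma \ref{uniform}, $k_g=\xi U(g_i)\xi^*+O(\e)$, where $\xi$ is the isometry with kernel $U(x)^*$.

For $y,y'\in Y^n$, the function $Z(x)=U(x^{-1}y)^*U(x^{-1}y')$ on $Y^n$ is within $O(\e)$ of a constant. By Bessel's inequality,
$$\sum_i\E\,\big\|\E(Z\mid x_i)-\E Z\big\|_2^2=O(\e^2).$$
If $y_i=g$ and $y_i'=h$, then $\E(Z\mid x_i=b)$ is the kernel of $k_{b^{-1}g}^*k_{b^{-1}h}$. Average over $y,y'$, and compare $b=1$ with $b=g$. Do the same with the roles of $x$ and $y$ exchanged. We find an $i$ such that, for all $g,h\in Y$,
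\begin{equation}\label{kernel}
k_g^*k_h=k_1^*k_{g^{-1}h}+O(\e/\sqrt n),\qquad k_gk_g^*=k_1k_1^*+O(\e/\sqrt n).
\end{equation}

Put $T=k_1^*k_1$ and $T'=k_1k_1^*$. Both are within $O(\e)$ of the projection $\xi\xi^*$, and they have the same spectral distribution. By \eqref{kernel}, $T'k_h=k_hT+O(\e/\sqrt n)$. Choose $t\in[\frac13,\frac23]$ by Lemma \ref{threshold} with $\eta=n^{-1/3}$, and let $q,q'$ be the spectral projections of $T,T'$ above $t$. Then $q'k_h=k_hq+O(n^{-1/6}\e)$.

Put $v_g=k_gT^{-1/2}q$ and $\rho(g)=v_1^*v_g$. Then $\rho(1)=q$ and $v_1v_1^*=q'$. Up to $O(n^{-1/6}\e)$,
$$\rho(g)^*\rho(h)=v_g^*q'v_h=v_g^*v_h=\rho(g^{-1}h)\qquad(g,h\in Y).$$
Rounding the $\rho(f_j)$ to unitaries of the corner at $q$ gives a map with defect $O(n^{-1/6}\e)$. Fix $n$ so large that this is at most $\e/2$.

Finally, $\rho(g)=\xi U(g_i)\xi^*+O(\e)$. By Proposition \ref{systems}, $U(g_i)$ is within $O_n(\e)$ of $\p(\kappa_p(\pr g))$, where $p$ is the $i$-th piece of $E_0$ times $I_0$. By Lemma \ref{kappa}(1), this is conjugate to $\psi\circ\Theta(g)$ up to $O_n(\e)$.
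\end{proof}

\begin{thm}\label{stable}
If $\psi$ has defect at most $\e$, then $\psi\circ\Theta$ is within $O(\e)$ of a homomorphism.

Consequently, let $M$ be a II$_1$-factor, $p\in M^\omega$ a projection and $\alpha\colon G\to\U(pM^\omega p)$ a homomorphism. Then there are finite projections $q_n\in\mathcal M$ and homomorphisms $\theta_n\colon G\to\U(q_n\mathcal Mq_n)$ such that
$$\lim_{n\to\omega}\|\theta_n(g)-x_n\otimes e_{11}\|_2=0$$
whenever $(x_n)$ represents $\alpha(\kappa(g))$.
\end{thm}

\begin{proof}
Starting from $\psi_0=\psi$, choose $\psi_{j+1}$ with defect at most $2^{-j-1}\e$, within $O(2^{-j}\e)$ of $\psi_j\Theta$. By Lemma \ref{kappa}, $\Theta^2=\lambda\kappa^3\pr$ is conjugate to $\Theta$ in $H$. So $\psi_{j+1}\Theta$ is within $O(2^{-j}\e)$ of $\psi_j\Theta^2$, and hence of $\psi_j\Theta$. The sequence $\psi_j\Theta$ is Cauchy, and its limit has defect zero.

For the second statement, lift $\alpha\circ\pr$ on the generators, apply the first statement, and compose with $\lambda$. This lifts $\alpha\kappa^3$, which is conjugate to $\alpha\kappa$.
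\end{proof}

\section{The group $\Gamma$}\label{sec:Gamma}

Let $K$ be a maximal non-uniform lattice in $\mathrm{PSp}(2,1)$. It is ICC and has property (T). We need four more standard facts. The first three come from superrigidity and arithmeticity \cite{Co,GS}, together with maximality. The last is \cite[Theorem 6.14 and Proposition 4.33]{DGO}.
\begin{enumerate}
\item[(K1)] $K\subset\mathrm{GL}_d(\Z)$ is the automorphism group of a $\Z$-form of the Lie algebra. It contains $a=\exp X\ne1$, with $X$ nilpotent and $\exp(yX)\in\mathrm{GL}_d(\Z[y])$.
\item[(K2)] Finite-dimensional unitary representations of $K$ have finite image.
\item[(K3)] A homomorphism with infinite image from a finite-index subgroup of $K$ to $K$ agrees, on a smaller finite-index subgroup, with conjugation by an element of the commensurator. If it is defined on all of $K$, it is inner.
\item[(K4)] $K$ has malnormal free subgroups of every finite rank.
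\end{enumerate}

\subsection{Undecidable amalgams}
There are disjoint computably enumerable sets $S^i_0,S^i_1$, for $i=1,2,3$, with the following property. Put $S^i=S_0^i\cup S_1^i$ and let $O_i$ be the oracle $(S^j)_{j\ne i}$. Then no set separating $S^i_0$ from $S^i_1$ is computable from $O_i$. This is the Friedberg--Muchnik construction \cite[Chapter VII]{So}: when the computation assigned to a witness $n$ outputs $\nu$, put $n$ into $S^i_{1-\nu}$ and restrain the oracle.

\begin{lem}\label{wild}
For each $i$ there are finitely presented groups $\Lambda_i^\pm\supset K$ with solvable word problem, and computable sequences $g_n^\pm\in\Lambda_i^\pm$, such that:
\begin{enumerate}
\item if $n\in S^i_\nu$, then $g_n^-=a^m$ and $g_n^+=a^{m+\nu}$ for some $m$;
\item membership in $K$ is decidable from $S^i$.
\end{enumerate}
\end{lem}

\begin{proof}
List the polynomials in $\Z[y_1,y_2,\dots]$, and enumerate $S^i$ at most one element per stage. We define two quotient rings $Z^\pm$. If $n$ enters $S^i_\nu$ at stage $s$, impose $y_n=m$ in $Z^-$ and $y_n=m+\nu$ in $Z^+$. Choose $m$ so that none of the first $s$ polynomials that is still nonzero becomes zero, in either ring. This excludes only finitely many $m$. Equality in $Z^\pm$ is then decidable, and membership in $\Z$ is decidable from $S^i$.

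The subgroup of $\mathrm{GL}_d(Z^\pm)$ generated by $K$ and $g_n^\pm=\exp(y_nX)$ has the required properties, apart from finite presentation. List its elements as $h_0=1,h_1,\dots$. Take its free product with a free group $\langle b,c\rangle$, and adjoin a letter conjugating $b^{-n}cb^n$ to $h_nc^{-n}bc^n$ for all $n$. The result is finitely generated. By Britton's lemma it has solvable word problem, and membership in the original group is decidable.

Finally, by \cite[Theorem 1.1]{BORS}, a finitely generated group with solvable word problem embeds without distortion in a finitely presented group with solvable word problem. Membership in the image is then decidable.
\end{proof}

Let $G_i^\pm$ be the group $G$ of Section \ref{sec:G} built from $\Lambda_i^\pm$. Computing in $\A$ shows that it has solvable word problem, and that membership in $\kappa\iota(K)$ is decidable from $S^i$.

Put $P=K\times K$, and let $K_1=K\times1$, $K_2=1\times K$, and $K_3$ be the diagonal. We identify each $K_i$ with $K$. Let $\Gamma_0$ be the tree of groups obtained by attaching all six $G_i^\pm$ to $P$, identifying $K_i$ with $\kappa\iota(K)\subset G_i^\pm$.

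\subsection{Tying the generators to $P$}
By (K4), choose a malnormal free subgroup $F*F'\subset K$, with $F\cong F'$ of large finite rank. Let $\Xi\subset P$ be the graph of an isomorphism $F\to F'$. It meets every $P$-conjugate of each $K_i$ trivially. So its nontrivial elements fix only the vertex $P$ in the Bass--Serre tree of $\Gamma_0$. Moreover,
\begin{equation}\label{malnormal}
\Xi\cap\gamma\Xi\gamma^{-1}\text{ is cyclic for every }\gamma\in\Gamma_0\setminus\Xi.
\end{equation}
Indeed, if the intersection is nontrivial, then $\gamma\in P$, and hence $\gamma\in F\times F'$ by malnormality. Now use that centralizers in $F$ are cyclic.

Choose finite generating sets of the $G_i^\pm$ outside $K_i$, and let $g$ range over their union. Write $\Xi$ as a free product of subgroups $\Xi_g$. Write each $\Xi_g$ as a free product of rank-two groups $D_{g,\alpha}$, for $\alpha\in A_5$, and $D'_{g,\alpha}$, for $1\neq\alpha\in A_5$. Put $D'_{g,1}=gD_{g,1}g^{-1}$.

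By ping-pong on the tree, $F_g=\langle\Xi_g,D'_{g,1}\rangle$ is the free product of these two groups, and its subgroups that fix a vertex are conjugate into one of them. Let $A_5$ act on $F_g$ by permuting the $D_{g,\alpha}$, and the $D'_{g,\alpha}$, regularly. Define $\Gamma$ by attaching each $V_g=F_g\rtimes A_5$ to $\Gamma_0$ along $F_g$. This gives a second tree, on which $\Gamma$ acts with free edge stabilizers. We call $P$, the $G_i^\pm$ and the $V_g$ the \emph{vertex groups}. The group $\Gamma$ is perfect, as it is generated by the $G_i^\pm$ and copies of $A_5$.

\begin{lem}\label{geometry}
Let $1\le i\le3$ and $\gamma\in\Gamma$.
\begin{enumerate}
\item Let $\Sigma,\Sigma'$ be conjugates of vertex groups. Then $\Sigma\cap\Sigma'$ is virtually free or conjugate into $K_i$, or else $\Sigma$ and $\Sigma'$ lie in a common subgroup whose word problem is decidable from $O_i$.
\item The group $P\cap\gamma K_i\gamma^{-1}$ is free or lies in a $P$-conjugate of $K_i$. For $j\ne i$, the group $G_j^\pm\cap\gamma K_i\gamma^{-1}$ is free.
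\item A finite-index subgroup of $P$ has its normalizer in $P$, and has trivial centralizer. In particular, $\Gamma$ is ICC.
\item Every non-cyclic subgroup of $D_{g,1}$ has trivial centralizer.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If the intersection is not virtually free, the second tree shows that $\Sigma,\Sigma'$ fix the same vertex of type $\Gamma_0$. Now $\Gamma_0$ is an amalgam over $K_i$ of $G_i^-$, $G_i^+$, and the subgroup generated by $P$ and the other $G_j^\pm$. All three have word problem decidable from $O_i$. Either $\Sigma,\Sigma'$ fix a common vertex of the corresponding tree, or their intersection fixes an edge.

(2) Again we may assume $\gamma\in\Gamma_0$. Along a path in the first tree, the type $i$ of an edge can change only at a vertex of type $P$. There, edge groups of different types meet trivially.

(3) Such a subgroup fixes no edge of either tree.

(4) Let $X\subset D_{g,1}$ be non-cyclic, and consider its fixed set in the second tree. By \eqref{malnormal} and malnormality of free factors, $X$ fixes exactly two edges at the vertex $\Gamma_0$, namely $F_g$ and $g^{-1}F_g$. Each leads to a vertex of type $V_g$ with $59$ further edges. At the far ends of these, $X$ appears as a subgroup of some $D_{g,\alpha}$ or $D'_{g,\alpha}$ with $\alpha\ne1$. By the same argument it fixes only one edge there. So the fixed set is a finite tree with centre $\Gamma_0$. The centralizer of $X$ therefore lies in $\Gamma_0$, hence in $\Xi$ by \eqref{malnormal}, and is trivial.
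\end{proof}

\section{The space $\Hom(N,N^\omega)$}\label{sec:hom}

Put $N=L(\Gamma)$ and $\mathcal N=N\bar\otimes B(\ell^2)$. A \emph{module} for a Kazhdan group $Q$ is a homomorphism $\theta\colon Q\to\U(q\mathcal Nq)$ with $\Tr q<\infty$. Submodules and intertwiners are taken in $\mathcal N$. An intertwiner in $L^2(\mathcal N)$ gives a bounded one by polar decomposition. A submodule is \emph{finite-dimensional} if it generates a finite-dimensional algebra.

We say that $\theta$ is \emph{over} $\Sigma\subset\Gamma$ if it takes values in some $M_n(L\Sigma)$. As in \cite{Po1}, write $\theta\prec\Sigma$ if $\theta$ has a nonzero intertwiner with a module over $\Sigma$. Write $\prec_{\Sigma'}$ for the same notion inside $L(\Sigma')$. A module with a finite-dimensional submodule satisfies $\theta\prec\Sigma$ for every $\Sigma$. We use three facts.
\begin{enumerate}
\item[(I1)] Every module embeds in a direct sum of modules over vertex groups. Indeed, in the algebra of an amalgam every nonzero module intertwines into one of the two sides \cite[Theorems 4.3 and 5.1]{IPP}. Iterate, and use maximality.
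\item[(I2)] A module over a virtually free group is a direct sum of finite-dimensional ones \cite{CJ}.
\item[(I3)] Let $v$ intertwine a module $\theta$ over $\Sigma$ with a module $\theta'$ over $\Sigma'$. The component of $v$ on each double coset $\Sigma'\gamma\Sigma$ is again an intertwiner. It vanishes unless $\theta\prec_\Sigma\Sigma\cap\gamma^{-1}\Sigma'\gamma$.
\end{enumerate}
For (I3), assume $\gamma=1$ and put $\Sigma_0=\Sigma\cap\Sigma'$. If $\theta\not\prec_\Sigma\Sigma_0$, then \cite[Corollary 2.3]{Po1} gives $h_n\in Q$ with $\|E_{\Sigma_0}(x\theta(h_n)y)\|_2\to0$ for all $x,y$ over $\Sigma$. For $x',y'$ over $\Sigma'$ we have
$$\langle\theta'(h_n)^*x'x\theta(h_n),y'y\rangle=\Tr\big(E_{\Sigma_0}(y'^*\theta'(h_n)^*x')E_{\Sigma_0}(x\theta(h_n)y^*)\big)\to0.$$
So no nonzero intertwiner is supported on $\Sigma'\Sigma$.

\subsection{Modules must cross the edges}

\begin{lem}\label{compute}
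Let $\theta$ be a $G_i^\pm$-module over a group $\Sigma$ whose word problem is decidable from an oracle $O$, and let $\eta>0$. There is an $O$-algorithm which, given $g$, outputs a matrix over $\mathbb Q(\sqrt{-1})[\Sigma]$ within $\eta$ of $\theta(g)$.
\end{lem}

\begin{proof}
Adding a trivial module, we may assume that $\theta$ is unital in $M_n(L\Sigma)$. Regard it as a representation of the finitely presented Kazhdan group $H$. Suppose $\psi$ has defect at most $\e$ and is within $\eta'$ of $\theta$ on the generators. Apply Lemma \ref{heat} to $\theta\oplus\psi$ and the off-diagonal matrix unit. This gives, for every word $g$,
$$\|\theta(g)-\psi(g)\|_2=O(\eta'+|g|\e).$$
Unitaries $\exp(x)$, with $x$ a skew-adjoint matrix over $\mathbb Q(\sqrt{-1})[\Sigma]$, are dense, and traces of their products are computable from $O$. Fix one tuple of them within $\eta'/3$ of $\theta$ on the generators. Given $g$, search for a tuple $\psi$ within $\eta'/2$ of that one and with defect less than $\eta'/|g|$. The search succeeds by density. Output an approximation of $\psi(g)$.
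\end{proof}

\begin{lem}\label{cross}
Let $\theta^\pm$ be $G_i^\pm$-modules, and let $\theta_0$ be a $K$-module contained in both $\theta^\pm\circ\iota|_K$. If $\theta_0$ is finite-dimensional, or if $\theta_0\not\prec K_i$, then $\theta_0(a)=\theta_0(1)$.
\end{lem}

\begin{proof}
We suppress $\iota$. Suppose first that $\theta_0(a)$ has an eigenvalue $\mu\ne1$. By (I1) we may assume that the $\theta^\pm$ are over vertex groups and that $\theta^\pm(a)$ have nonzero eigenprojections $e^\pm$ for $\mu$. If $n\in S^i_\nu$, the numbers $\Tr(\theta^\pm(g_n^\pm)e^\pm)/\Tr e^\pm$ have ratio $\mu^\nu$. By Lemma \ref{compute} they can be computed to any accuracy fixed in advance. This separates $S_0^i$ from $S_1^i$, which is impossible.

Now suppose $\theta_0\not\prec K_i$. By (I1), it suffices to treat modules $\theta^\pm$ over vertex groups $\Sigma^\pm$, and to show that $\theta^+(a)v=v$ for every $K$-intertwiner $v$ from $\theta^-$ to $\theta^+$ that factors through $\theta_0$.

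Inside $L(\Sigma^-)$, split off the largest part of $\theta^-|_K$ that embeds in a sum of modules over subgroups which are virtually free or conjugate into $K_i$. By (I2), $v$ vanishes on this part. Apply (I3) and Lemma \ref{geometry}(1) to the remainder. After conjugation, each nonzero component $w$ of $v$ lies, together with $\theta^\pm$, over a group whose word problem is decidable from $O_i$. For $n\in S^i_\nu$,
$$\theta^+(g_n^+)^*\,w\,\theta^-(g_n^-)=\theta^+(a)^{-\nu}w.$$
The same holds for the polar part of $w$. If $\theta^+(a)w\neq w$, Lemma \ref{compute} lets us separate $S_0^i$ from $S_1^i$ using $O_i$. So every component of $v$ is fixed by $\theta^+(a)$.
\end{proof}

\subsection{Modules that preserve the diagonal}
Let $\theta$ be a $K$-module in $M_n(LK)$. Call $\xi\in\ell^2(K)^n$ \emph{group-like} if $\theta(h)\xi=\xi u_{\delta(h)}$ for all $h$ in some finite-index subgroup $K_0$, where $\delta\colon K_0\to K$ is a homomorphism. The group-like vectors span a submodule. Two such modules $\theta_1,\theta_2$ give a $P$-module $\theta_1\otimes\theta_2$ over $P$.

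\begin{lem}\label{grouplike}
If $(\theta_1\otimes\theta_2)|_{K_3}\prec_PK_3$, then $\theta_1$ and $\theta_2$ have nonzero group-like vectors.
\end{lem}

\begin{proof}
Let $\mathcal H_j=\theta_j(1)\ell^2(K)^n$, with its commuting left and right actions of $K$. The hypothesis gives a third module $\theta_3$ and a nonzero bounded map $T\colon\mathcal H_3\to\mathcal H_1\otimes\mathcal H_2$ that is equivariant for both actions. Suppressing matrix indices,
$$T\delta_k=\sum_{x,y}t(x,y)\,\delta_{xk}\otimes\delta_{yk},\qquad t\in\ell^2(K\times K).$$
For $\xi\in\mathcal H_1$ let $T_\xi=(\xi^*\otimes1)T$. The norm $\|T_\xi\|$ is invariant under both actions. So is the weakly compact set $B\subset\mathcal H_1$ of columns over $L(K)$ of operator norm at most $1$. For $\xi\in B$,
$$\|T_\xi\|_{\rm HS}^2=\sum_y\|t(\cdot,y)^*\xi\|_2^2\le\|t\|_2^2.$$
Thus, uniformly on $B$, we can approximate $T_\xi$ by operators $T'_\xi$ coming from finitely supported kernels. For such a kernel, $T'_\xi$ is compact and $\|T'_\xi\|=O(\|\xi\|_{\ell^\infty})$.

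Choose $c>0$ so that $B_c=\{\xi\in B:\|T_\xi\|\ge c\}$ is nonempty. We claim that every sequence $\xi_m\in B_c$ has right translates with a weak cluster point in $B_c$. Pass to a subsequence and successively extract the largest weak limits of translates. This gives the usual profile decomposition
$$\xi_m=\sum_{j\le J}\xi^ju_{k_m^j}+r_m^J.$$
Here $\xi^j\in B$ is the weak limit of $\xi_mu_{k^j_m}^*$, and $k^j_m(k_m^{j'})^{-1}\to\infty$ for $j\ne j'$. Also $\sum_j\|\xi^j\|_2^2<\infty$, and $\limsup_m\|r^J_m\|_{\ell^\infty}\to0$ as $J\to\infty$. The translates of the compact operators $T'_{\xi^j}$ are asymptotically orthogonal. So $\limsup_m\|T'_{\xi_m}\|\le\sup_j\|T'_{\xi^j}\|$, and the same inequality follows for $T$. Since $\|T_{\xi^j}\|\to0$, the supremum is attained, proving the claim.

By the claim, the vectors of least $2$-norm in $B_c$ form a nonempty invariant set that is compact modulo right translations. Let $K'\subset K$ be torsion-free of finite index. The quotient of that set by $K'$ is a compact metric space on which $K$ acts isometrically. By (K2), the closure of $K$ in its isometry group is profinite.

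Fix $\xi$ in the set, and $0<r<\|\xi\|_2$ with $\|\xi u_k-\xi\|_2>3r$ for $1\neq k\in K'$. For $h$ in some finite-index subgroup, there is a unique $\delta(h)\in K'$ with $\|\theta_1(h)\xi-\xi u_{\delta(h)}\|_2<r$. The choice of $r$ makes $\delta$ a homomorphism. The vector of least norm in the closed convex hull of the $\theta_1(h)\xi u_{\delta(h)}^*$ is nonzero and group-like. The argument for $\theta_2$ is the same.
\end{proof}

For a $P$-module $\theta$, let $z_i$ be the projection onto the largest submodule of $\theta|_{K_i}$ which has no nonzero finite-dimensional submodule and all of whose nonzero submodules are $\prec K_i$. It is central in the commutant of $\theta(K_i)$. In particular $z_1$ and $z_2$ commute with $\theta(P)$ and with each other.

\begin{prop}\label{standard}
Suppose $\Tr\theta(1)<2$ and $z_1z_2z_3\ne0$. Then there are $v\in\mathcal N$ with $v^*v=1\otimes e_{11}$, and a character $\chi$ of $P$, such that $\theta(h)v=\chi(h)vu_h$ for all $h\in P$.
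\end{prop}

\begin{proof}
Let $\theta^0=z_1z_2\theta$. By (I2), (I3) and Lemma \ref{geometry}(2), a $K$-module over $P$ that is $\not\prec_PK_i$ is also $\not\prec K_i$. Likewise, for any other vertex group there is $i\in\{1,2\}$ such that $K$-modules over it without finite-dimensional submodules are $\not\prec K_i$. So by (I1), $\theta^0$ embeds in a sum of modules $\theta'$ over $P$ such that, for $i=1,2$, all nonzero submodules of $\theta'|_{K_i}$ in $L(P)$ are $\prec_PK_i$.

Each such $\theta'$ embeds in a sum of modules $\theta_1\otimes\theta_2$. To see this, cut by a central projection of the commutant of $\theta'(K_1)$, so that $\theta'|_{K_1}$ embeds in some $\theta_1\otimes1$. Then $\theta'(K_2)$ lies in a corner of $\mathcal Q\bar\otimes L(K_2)$, where $\mathcal Q$ is the relative commutant of $\theta_1$. It intertwines into $L(K_2)$ inside this algebra. Otherwise there would be $h_n\in K_2$ with $(\Tr\otimes\mathrm{id})(x\theta'(h_n))\to0$ for all $x\in\mathcal Q$. Applying $E_{\mathcal Q}$ would give the same for all $x$ over $K_1$, contradicting $\theta'|_{K_2}\prec_PK_2$. So $\theta'$ has a nonzero intertwiner with some $\theta_1\otimes\theta_2$, and we conclude by maximality.

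Split each $\theta_j$ into the span of its group-like vectors and the complement. By Lemma \ref{grouplike}, a product involving a complement is $\not\prec K_3$ on $K_3$. Since $z_1z_2z_3\ne0$, the module $\theta^0$ must meet a product of group-like parts. So there is a nonzero column $v$ over $L^2(N)$ with
$$\theta^0(h)v=vu_{\delta(h)}\qquad(h\in P_0),$$
where $P_0\subset P$ has finite index and $\delta=\delta_1\times\delta_2$. Both $\delta_j$ have infinite image, as $\theta^0|_{K_j}$ has no finite-dimensional submodule. By (K3), we may assume that $P_0$ is normal and $\delta$ is injective with finite-index image in $P$.

By Lemma \ref{geometry}(3), $L(\delta(P_0))'\cap N=\mathbb C$. So $v$ can be normalized to an isometry, whose range has trace $1$. Because $\Tr\theta(1)<2$, no two such isometries have orthogonal ranges. In particular $v$ is unique up to a scalar, and $w=v^*\theta(h)v\ne0$ for every $h\in P$.

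We have $u_{\delta(hkh^{-1})}w=wu_{\delta(k)}$ for $k\in P_0$. By Lemma \ref{geometry}(3), the Fourier support of $w$ is a single element $\tilde\delta(h)$, and this lies in $P$. Uniqueness of $v$ gives $\theta(h)v=\chi(h)vu_{\tilde\delta(h)}$. So $\chi$ is a character and $\tilde\delta$ is an endomorphism of $P$ extending $\delta$. It preserves $K_1$ and $K_2$, since each is the centralizer in $P$ of any finite-index subgroup of the other. By (K3) it is inner, and we absorb it into $v$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\pi\colon N\to pN^\omega p$ be a unital embedding, with $p\ne0$. All estimates below are along $\omega$. By Theorem \ref{stable}, there are $G_i^\pm$-modules $\theta^\pm_{i,n}$ such that $\theta^\pm_{i,n}\circ\iota|_K$ lifts $\pi|_{K_i}$.

We first lift $\pi|_P$. Let $\rho_1,\rho_2$ be the lifts on $K_1,K_2$ at index $n$, and let $\mathcal Q$ be the relative commutant of $\rho_1$ in its corner. By property (T) for $K_1$, the positive definite function $h\mapsto E_{\mathcal Q}(\rho_1(1)\rho_2(h)\rho_1(1))$ is within $o(1)$ of $\rho_2$ on each element. Dilate it to a representation $\rho$ of $K_2$ in $\mathcal Q\bar\otimes B(\ell^2)$, writing it as $V^*\rho(\cdot)V$. Then $VV^*$ is almost invariant in $L^2$ and almost a projection. By property (T) for $K_2$, it is within $o(1)$ of an invariant finite projection. Cutting $\rho_1\otimes1$ and $\rho$ by that projection, and conjugating, gives $P$-modules $\theta_n$ that lift $\pi|_P$.

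Two $K$-modules within $o(1)$ of each other on generators have an intertwiner within $o(1)$ of the identity, again by property (T). So a submodule of $\theta_n|_{K_i}$ with complement of trace $o(1)$ is contained in both $\theta^\pm_{i,n}\circ\iota|_K$. The copy of $a$ in $K_i$ has infinite order, so the fixed projection of $\theta_n(a)$ has trace $o(1)$. By Lemma \ref{cross}, $\Tr(\theta_n(1)-z_i)=o(1)$ for $i=1,2,3$.

Since $\Tr\theta_n(1)\to\tau(p)\in(0,1]$, Proposition \ref{standard} applies to $\theta_n$ for $\omega$-almost all $n$. It gives $\Tr\theta_n(1)\ge1$, so $p=1$, and the isometries $v$ are within $o(1)$ of unitaries of $N$. After conjugating $\pi$, we therefore have $\pi(u_h)\in\mathbb Tu_h$ for all $h\in P$.

Let $\Gamma'\supset P$ be the subgroup of all $\gamma$ with $\pi(u_\gamma)\in\mathbb Tu_\gamma$, and let $D=D_{g,1}$. We claim that $\gamma D\gamma^{-1}\subset\Gamma'$ implies $\gamma\in\Gamma'$. Indeed, $u_\gamma^*\pi(u_\gamma)$ is then a joint eigenvector for conjugation by $D$. By Lemma \ref{geometry}(4), $D$ acts on $\Gamma\setminus\{1\}$ with cyclic stabilizers. The resulting representation is weakly contained in the regular one, so it has no approximate eigenvectors. Hence $u_\gamma^*\pi(u_\gamma)$ is a scalar.

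Each $\alpha\in A_5\subset V_g$ conjugates $D$ onto $D_{g,\alpha}\subset P$, so $A_5\subset\Gamma'$. For $\alpha\neq1$ we then get $gDg^{-1}=\alpha^{-1}D'_{g,\alpha}\alpha\subset\Gamma'$, so $g\in\Gamma'$. Thus $\Gamma'=\Gamma$. The scalars form a character of the perfect group $\Gamma$, so they are all $1$, and $\pi$ is the diagonal embedding. \qed

\section{Concluding remarks}

By \cite{AK}, the factor $N$ does not embed into $R^\omega$. Our argument does not rely on any earlier refutation of Connes' embedding problem.

The factor $N$ is full, by Lemma \ref{geometry}(4), and comes from a nontrivial amalgam. We do not know whether a nonamenable factor with the Jung property can be McDuff, or can have property (T).

\end{document}
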